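\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\bn}{\boldsymbol{n}}
\newcommand{\fb}{\boldsymbol{f}}
\newcommand{\bg}{\boldsymbol{g}}
\newcommand{\btau}{\boldsymbol{\tau}}
\newcommand{\bsigma}{\boldsymbol{\sigma}}
\newcommand{\beps}{\boldsymbol{\varepsilon}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\rQ}{\mathrm{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
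\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\vdiv}{div}
\DeclareMathOperator{\bdiv}{\mathbf{div}}
\DeclareMathOperator{\dist}{dist}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\tnorm}[1]{|\!|\!| #1|\!|\!|}
\newcommand{\jump}[1]{[\![ #1]\!]}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{A robust inf-sup condition and a nearly linear time solver\\
for Stokes flow in arbitrary geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We identify the natural pressure norm for Stokes flow and nearly incompressible
elasticity on an arbitrary domain, in two or three dimensions, that carries a
quasi-uniform mesh of $n$ elements. Up to powers of $\log n$, it is the energy
norm of an explicit resistor network with $O(n)$ nodes. No assumption is made on
the shape of the domain, so every connected voxel image is covered. We obtain a
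global inf-sup condition that is robust in the material parameters and, up to
these logarithms, in the geometry. It leads to a solver of nearly linear
complexity and to two-sided a posteriori bounds for its iterates. In 3D the proof
removes the obstacles one range of sizes at a time, using a $W^{1,1}$ extension
that increases the total variation only by a factor close to one.
\end{abstract}

\section{Introduction}\label{sec:intro}
Slow viscous flow through rocks, filters, electrodes and tissues is computed by
solving the Stokes equations on domains $\Omega$ that come from images. These
domains contain throats, dead ends, fibres and clouds of grains of all sizes. The
classical theory measures the pressure in $L^2(\Omega)$ and preconditions it with
a mass matrix \cite{ESW}. Its constants depend on the inf-sup constant
$\beta(\Omega)$, which is already of order $1/n$ for a straight channel made of
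$n$ cells \cite{CO}. The problem considered here is to find a sparse, computable
pressure norm that is correct for \emph{every} geometry, and with it a solver
whose cost is essentially proportional to $n$.

Several classes of domains are understood. For channels, a weighted Laplacian is
combined with the mass matrix in \cite{MBF}, and an inf-sup condition independent
of the aspect ratio is proved for slender domains in \cite{SKKM}. These are the
works closest to ours. Diffusion-type preconditioners for tight voxel geometries
are studied computationally in \cite{PIOM}, and resistor networks have been used
as models of porous media since \cite{Fatt}. When Hardy's inequality holds, the
inf-sup condition is equivalent to a Poincar\'e inequality weighted by the
distance to the boundary \cite{Duran,JKK}. In 3D that weight can be wrong by a
power of $n$ (Section~\ref{sec:ex2}). Well-separated holes are handled by
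restriction operators \cite{Allaire,DFL}, and random holes that may cluster by a
hierarchy of local corrections \cite{GH}. All of these estimates need a structural
hypothesis on $\Omega$. On the algorithmic side, graph Laplacians \cite{ST,KS}, and
hence scalar finite element systems \cite{BHV}, can be solved in nearly linear
time. This does not carry over automatically to vector problems \cite{KZ}, and
nested dissection \cite{George} needs in general $O(n^2)$ operations in 3D.

We remove the structural hypothesis. With $\Lambda:=2+\log_2 n$, we construct a
network whose energy norm $\tnorm{\cdot}$ satisfies
\[
\Lambda^{-15}\,\tnorm{p}\;\lesssim\;\norm{\nabla p}_{H^{-1}(\Omega)}
\;\lesssim\;\Lambda^{7/2}\,\tnorm{p}\qquad\forall p\in L^2(\Omega),
\]
where the constants depend only on the shape of the elements
(Theorem~\ref{th:main}). It follows that standard mixed discretisations can be
solved to relative accuracy $\epsilon$ in $O(n\Lambda^{41}\log(2/\epsilon))$
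operations (Theorem~\ref{th:solver}). To our knowledge, this is the first
description of the Stokes pressure norm, and the first nearly linear complexity
bound, that holds for all geometries. The exponents have not been optimised, and we
do not prove bounds free of logarithms.

The abstract inf-sup condition (Lemma~\ref{lem:infsup}) and the a posteriori bounds
(Theorem~\ref{th:apost}) follow the analysis of stress-assisted diffusion by Dassi,
Khot, Rubiano and Ruiz-Baier \cite{DKRR}, which builds on \cite{Braess,BKMR}; see
also \cite{MW}. They put the parameters into the norms, prove a global inf-sup
condition for the perturbed saddle-point problem, and read off error control from
the residual. Their interpolation estimates come from a Cl\'ement operator and from
divergence problems posed on single star-shaped cells. Their constants are
independent of the Lam\'e parameters, but they depend on $\beta(\Omega)$. Here the
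geometry itself is treated as the parameter, and the divergence is inverted only on
cubes and elements. Lemma~\ref{lem:hardy} is a dyadic form of a capacitary
Poincar\'e inequality \cite{Mazya}, proved with Frostman's construction. Treating
holes in order of size is an idea of \cite{GH}. The new ingredients are the network
and the argument of Section~\ref{sec:3d}, which keeps the constants under control
over an unbounded number of scales.

\head{Plan of the paper.} Section~\ref{sec:problem} states the problem and an
abstract global inf-sup condition. The network is defined in
Section~\ref{sec:network}. Section~\ref{sec:norm} proves the norm equivalence,
except for one estimate in 3D, which is the subject of Section~\ref{sec:3d}. The
solver and the error estimator are analysed in Section~\ref{sec:fem}, and
Section~\ref{sec:examples} gives two examples.

\head{Recurrent notation.} Throughout, $d\in\{2,3\}$. Cubes are axis-parallel, and
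open unless stated otherwise. The side of a cube $S$ is $\ell(S)$, and $aS$ is the
concentric cube of side $a\ell(S)$. The function $\dist$ refers to the maximum
norm. For a closed set $X$ and an open set $G$ we put
$X^{+t}:=\{y:\dist(y,X)\le t\}$ and $G^{-t}:=\{y:\dist(y,G^c)>t\}$. The $L^2$ norm
on $X$ is $\norm{\cdot}_X$, the mean of $v$ over $X$ is $\bar v_X$, and
$(\cdot,\cdot)$ and $\norm{\cdot}$ refer to $L^2(\Omega)$. Functions on $\Omega$
are extended by zero. We write $A\lesssim B$ if $A\le CB$, where $C$ depends only
on the constant $\rho$ in (M2) below and, in Section~\ref{sec:fem}, on the
polynomial degree. We write $A\approx B$ if $A\lesssim B\lesssim A$.

\section{The Stokes problem in a general geometry}\label{sec:problem}
This section fixes the setting and reduces robust stability to the description of
one norm.

\head{Mesh assumptions.} Let $\cT$ be a conforming mesh of $n\ge2$ simplices, or of
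$n\ge 2$ cubes, and let $\Omega$ be the interior of the union of the closed
elements. We choose the mesh size as the unit of length and assume the following.
\begin{itemize}
\item[\textbf{(M1)}] $\Omega$ is connected.
\item[\textbf{(M2)}] Every element has Euclidean diameter at most $1$ and contains
a ball of radius $\rho>0$.
\end{itemize}
The domain need not be Lipschitz. Every point of $\partial\Omega$ lies on a
boundary face of $\cT$. We denote by $\bar p$ the piecewise constant function with
values $\bar p_T$, $T\in\cT$, and by $\jump{\cdot}$ the jump across an interior
face $F$.

\head{Model problem.} For $\mu>0$, $\lambda\in(0,\infty]$ and
$\fb\in L^2(\Omega)^d$, we consider
\[
-\bdiv(2\mu\beps(\bu)-p\mathbb I)=\fb,\qquad \vdiv\bu+\lambda^{-1}p=0
\quad\text{in }\Omega,\qquad \bu=\boldsymbol 0\quad\text{on }\partial\Omega,
\]
where $\beps(\bu)$ is the symmetric gradient. This is Stokes flow if
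$\lambda=\infty$, and elasticity in Herrmann's form otherwise.

\subsection{Weak formulation}
Let $\bV:=H^1_0(\Omega)^d$ and $\rQ:=\{q\in L^2(\Omega):(q,1)=0\}$. Put
$a(\bu,\bv):=2\mu(\beps(\bu),\beps(\bv))$, $b(\bv,q):=-(q,\vdiv\bv)$ and
\[
\cA(\bu,p;\bv,q):=a(\bu,\bv)+b(\bv,p)+b(\bu,q)-\lambda^{-1}(p,q).
\]
We seek $(\bu,p)\in\bV\times\rQ$ such that
\begin{equation}\label{eq:weak}
\cA(\bu,p;\bv,q)=(\fb,\bv)\qquad\forall(\bv,q)\in\bV\times\rQ .
\end{equation}

\subsection{Parameter-dependent norms and robust solvability}
Set $\norm{\bv}_\bV^2:=a(\bv,\bv)$. On any domain, integration by parts gives
$\mu\norm{\nabla\bv}^2\le\norm{\bv}_\bV^2\le2\mu\norm{\nabla\bv}^2$ and
$\norm{\vdiv\bv}\le\norm{\nabla\bv}$. Define
\[
\norm{\nabla p}_{-1}:=\sup_{\bv\in\bV}\frac{(p,\vdiv\bv)}{\norm{\nabla\bv}},
\qquad
\beta(\Omega):=\inf_{p\in\rQ}\frac{\norm{\nabla p}_{-1}}{\norm p}\le 1.
\]
For a closed subspace $\mathbf W\subset\bV$, let
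\[
|q|_{\mathbf W}:=\sup_{\bv\in\mathbf W}\frac{b(\bv,q)}{\norm{\bv}_\bV},\qquad
N_{\mathbf W}(\bv,q)^2:=\norm{\bv}_\bV^2+|q|_{\mathbf W}^2+\lambda^{-1}\norm q^2 .
\]
The next lemma is the coercive case of the global inf-sup condition in
\cite[Section~2.2]{DKRR}.

\begin{lemma}\label{lem:infsup}
For all $(\bu,p),(\bv,q)\in\mathbf W\times\rQ$ we have
$|\cA(\bu,p;\bv,q)|\le2N_{\mathbf W}(\bu,p)N_{\mathbf W}(\bv,q)$. For each
$(\bu,p)\in\mathbf W\times\rQ$ there is $\bv\in\mathbf W$ with
\[
\cA(\bu,p;\bv,-p)\ge\tfrac12N_{\mathbf W}(\bu,p)^2,\qquad
N_{\mathbf W}(\bv,-p)\le2N_{\mathbf W}(\bu,p).
\]
\end{lemma}
\begin{proof}
The first bound is the Cauchy--Schwarz inequality. Let $\bz\in\mathbf W$ satisfy
$a(\bz,\cdot)=b(\cdot,p)$ on $\mathbf W$, so that $\norm{\bz}_\bV=|p|_{\mathbf W}$.
For $\bv:=\bu+\bz$ we find
$\cA(\bu,p;\bv,-p)=\norm{\bu}_\bV^2+a(\bu,\bz)+\norm{\bz}_\bV^2+\lambda^{-1}\norm p^2$,
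and both claims follow.
\end{proof}

Since $|p|_\bV\approx(2\mu)^{-1/2}\norm{\nabla p}_{-1}$, the geometry enters only
through $\norm{\nabla p}_{-1}$.

\section{The pore network}\label{sec:network}
The nodes of the network are the elements of $\cT$ and those cubes in which the
solid is too sparse to slow down the flow.

\subsection{Clear cubes}
A \emph{dyadic cube} is a set $L(z+(0,1)^d)$ with $z\in\Z^d$ and
$L\in\{1,2,4,\dots\}$. Its parent is denoted by a hat. A dyadic unit cube is
\emph{solid} if its closure is not contained in $\Omega$. Let $m(S):=1$ for solid
unit cubes, $m(S):=0$ for the other unit cubes, and
\[
m(S):=\min\Big\{\ell(S)^{d-2},\ \sum_{R:\,\hat R=S}m(R)\Big\}
\qquad\text{if }\ell(S)\ge2 .
\]
Thus $m$ is the dyadic $(d-2)$-dimensional content of the solid. Let
$\gamma\in(0,\frac1{12}]$ be an absolute constant, to be fixed in
Section~\ref{sec:proof3d}. A dyadic cube $S$ of side $L$ is \emph{clear} if
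\[
\sum\{m(R):R\subset9S\text{ dyadic},\ \ell(R)=L\}<\gamma L^{d-2},
\]
and \emph{obstructed} otherwise. For a clear cube $S$ of side $L$, let $\cP(S)$ be
the set of maximal cubes among the dyadic $P\subset9S$ with $\ell(P)\le L$ and
$m(P)=\ell(P)^{d-2}$. We call its members \emph{obstacles}.

\begin{lemma}\label{lem:cover}
Let $S$ be clear with side $L$. The closed obstacles cover $9S\setminus\Omega$, and
$\sum_{P\in\cP(S)}\ell(P)^{d-2}<\gamma L^{d-2}$. In particular,
$\cP(S)=\emptyset$ if $d=2$ or $L=1$. If $1\le D\le L$ and $B$ is a cube of side at
most $5D$, then, with an absolute constant,
\begin{equation}\label{eq:pack}
\sum\{\ell(P)^{d-2}:P\in\cP(S),\ \ell(P)\le D,\ \overline P\cap B\ne\emptyset\}
\lesssim D^{d-2}.
\end{equation}
\end{lemma}
\begin{proof}
Every solid unit cube in $9S$ lies in an obstacle, which proves the covering
property. Let $R\subset9S$ be dyadic with $\ell(R)\le L$. If $R$ is not strictly
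contained in an obstacle, induction on $\ell(R)$ gives
$\sum_{P\subset R}\ell(P)^{d-2}=m(R)$. Otherwise this sum is empty. Summing over
the cubes $R$ of side $L$ gives the second claim. The obstacles in
\eqref{eq:pack} lie in a bounded number of dyadic cubes $R$ with
$D/2<\ell(R)\le D$, and $m(R)\le D^{d-2}$.
\end{proof}

\subsection{The network norm}
We join the following pairs of nodes by an edge $e$ of conductance $c_e$:
\begin{itemize}
\item[\textbf{(E1)}] two elements that share a face, with $c_e=1$;
\item[\textbf{(E2)}] an element and a clear unit cube that meets it, with $c_e=1$;
\item[\textbf{(E3)}] a clear cube of side $L$ and another clear cube, which is
either its parent or has side $L$ and touches it, with $c_e=L^d$.
\end{itemize}
For a function $x$ on the nodes, let $\cE(x):=\sum_{e=\{i,j\}}c_e(x_i-x_j)^2$.
Define
\[
\cE_*(\bar p):=\min\{\cE(x):x_T=\bar p_T\ \ \forall T\in\cT\},\qquad
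\tnorm p^2:=\norm{p-\bar p}^2+\cE_*(\bar p).
\]
By (M1) all elements lie in one component of the network. Hence $\tnorm\cdot$ is a
norm on $\rQ$, and the other components may be discarded.

\begin{lemma}\label{lem:size}
Clear cubes satisfy $\ell(S)^d\le2n$. The network has $O(n)$ nodes and edges, and
it can be built in $O(n\Lambda^2)$ operations.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:cover}, at least half of a clear cube lies in $\Omega$. As
$|\Omega|\le n$, there are at most $2n/L^d$ clear cubes of side $L$. The degrees of
the nodes are bounded. A dyadic cube that misses $\Omega$ has $m=\ell^{d-2}$. So
the recursion for $m$ only visits the $O(n)$ cubes per level that meet $\Omega$,
and there are $O(\Lambda)$ levels, each requiring a sort.
\end{proof}

\section{Equivalence of the pressure norms}\label{sec:norm}
This section compares $\norm{\nabla p}_{-1}$ with $\tnorm p$. The upper bound comes
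from splitting a velocity field by scales. The lower bound comes from an estimate
of the pressure on clear cubes.

\subsection{Preliminary toolkit}
We use Bogovski\u{\i}'s theorem \cite[Section~III.3]{Galdi} in the following form.
Let $B$ be a cube or an element, let $1<s<\infty$, and let
$\phi\in C_c^\infty(B)$ have mean zero. Then there is $\bv\in C_c^\infty(B)^d$ with
$\vdiv\bv=\phi$ and $\norm{\nabla\bv}_{L^s(B)}\le C\norm\phi_{L^s(B)}$, where $C$
depends only on $s$ and, for an element, on $\rho$.

\begin{lemma}\label{lem:necas}
Let $B$ be a cube of side $r$. Let $q,\bg\in L^1(B)$ and $\btau\in L^2(B)$ satisfy
$\nabla q=\bdiv\btau+\bg$ in the sense of distributions in $B$. Then
\begin{equation}\label{eq:necas1}
\norm{q-\bar q_B}_{L^1(B)}\lesssim r^{d/2}\norm\btau_B+r\norm\bg_{L^1(B)} .
\end{equation}
If $\bg=\boldsymbol0$, $q\in L^2(B)$, and $B$ is a cube or an element, then
\begin{equation}\label{eq:necas2}
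\norm{q-\bar q_B}_B\lesssim\norm\btau_B .
\end{equation}
\end{lemma}
\begin{proof}
With $\phi$ and $\bv$ as above,
$\int_Bq\phi=\int_B\btau:\nabla\bv-\int_B\bg\cdot\bv$. The choice $s=2$ gives
\eqref{eq:necas2}. For $s=4>d$, the H\"older and Morrey inequalities give
$r^{-d/2}\norm{\nabla\bv}_B+r^{-1}\norm\bv_{L^\infty}\lesssim\norm\phi_{L^\infty}$,
and \eqref{eq:necas1} follows by duality.
\end{proof}

\begin{lemma}\label{lem:fried}
If $S$ is a cube of side $1$ whose closure meets $\Omega^c$, then
$\norm\bv_{3S}\lesssim\norm{\nabla\bv}_{3S}$ for all $\bv\in\bV$.
\end{lemma}
\begin{proof}
Either $\bv$ vanishes on $S$, or $\overline S$ meets a boundary face of an element
$T\subset3\overline S$, and then $\norm\bv_T\lesssim\norm{\nabla\bv}_T$. In both
cases $\bv$ is controlled on a subset of measure $\gtrsim1$. We conclude with the
Poincar\'e inequality on $3S$.
\end{proof}

\begin{lemma}\label{lem:hardy}
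If $S$ is obstructed and $L=\ell(S)\lesssim n$, then
$\norm\bv_{11S}\lesssim\Lambda L\norm{\nabla\bv}_{11S}$ for all $\bv\in\bV$.
\end{lemma}
\begin{proof}
There is a dyadic $R\subset9S$ of side $L$ with $m(R)\ge9^{-d}\gamma L^{d-2}$. Put
$\nu(R):=m(R)$. Going down the tree, divide the mass $\nu(P)$ of each cube among
its children in proportion to their values of $m$. By induction,
$\nu(P)\le m(P)\le\ell(P)^{d-2}$. The masses on each level add up to $m(R)$, and
the unit cubes with positive mass are solid. Telescoping along each branch gives
\[
m(R)|\bar\bv_R|\le\sum_{P\subsetneq R}\nu(P)|\bar\bv_P-\bar\bv_{\hat P}|
+\sum_{P\subset R,\ \ell(P)=1}\nu(P)|\bar\bv_P| .
\]
Here $|\bar\bv_P-\bar\bv_{\hat P}|\lesssim\ell(P)^{1-d/2}\norm{\nabla\bv}_{\hat P}$,
and Lemma~\ref{lem:fried} applies in the last sum. On each level,
$\sum_P\nu(P)^2\ell(P)^{2-d}\le m(R)$. The Cauchy--Schwarz inequality on each of
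the $O(\Lambda)$ levels yields
\[
|\bar\bv_R|\lesssim\Lambda\,m(R)^{-1/2}\norm{\nabla\bv}_{11S}
\lesssim\Lambda L^{1-d/2}\norm{\nabla\bv}_{11S}.
\]
The Poincar\'e inequality on $11S$ completes the proof.
\end{proof}

\subsection{Upper bound}
\begin{lemma}\label{lem:upper}
For all $p\in L^2(\Omega)$ we have
$\norm{\nabla p}_{-1}\lesssim\Lambda^{7/2}\tnorm p$.
\end{lemma}
\begin{proof}
Let $\bv\in\bV$. Since $|(p-\bar p,\vdiv\bv)|\le\norm{p-\bar p}\norm{\nabla\bv}$,
it suffices to estimate $(\bar p,\vdiv\bv)$. Let $x$ attain the minimum
$\cE_*(\bar p)$.

\emph{Step 1 (Splitting the velocity).} Let $L_*$ be the smallest power of $2$ with
$L_*^d>2n$. Below, $L$ and $L'$ run over the $O(\Lambda)$ powers of $2$ in
$[1,L_*]$. Let $Z_L$ be the union of the cubes $3\overline S$ over all obstructed
$S$ of side $L$. Set
\[
\zeta_L:=\max\{0,1-L^{-1}\dist(\cdot,Z_L)\},\qquad
\omega_L:=\max_{L'\le L}\zeta_{L'},\qquad\theta_L:=\omega_L-\omega_{L/2},
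\]
with $\zeta_L:=0$ if $Z_L=\emptyset$, and $\omega_{1/2}:=0$. By
Lemma~\ref{lem:size} we have $\omega_{L_*}=1$, so $\sum_L\theta_L=1$. Moreover,
$0\le\theta_L\le\zeta_L$ and $|\nabla\theta_L|\le2\sum_{L'}|\nabla\zeta_{L'}|$
almost everywhere. The support of $\zeta_L$ is covered by the cubes $5\overline S$
with $S$ obstructed of side $L$. Lemma~\ref{lem:hardy} and finite overlap give
$\norm\bv_{\operatorname{supp}\zeta_L}\lesssim\Lambda L\norm{\nabla\bv}$. Hence
$\bv_L:=\theta_L\bv\in\bV$ satisfies
\begin{equation}\label{eq:vL}
L^{-1}\norm{\bv_L}+\norm{\nabla\bv_L}\lesssim\Lambda^2\norm{\nabla\bv}.
\end{equation}

\emph{Step 2 (The finest scale).} Integration by parts, the trace inequality and
the edges (E1) give
\[
|(\bar p,\vdiv\bv_1)|=\Big|\sum_F\int_F\jump{\bar p}\,\bv_1\cdot\bn\Big|
\lesssim\cE(x)^{1/2}(\norm{\bv_1}+\norm{\nabla\bv_1}).
\]

\emph{Step 3 (The other scales).} Let $L\ge2$ and
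$W:=\{y\in\Omega:\theta_L(y)>0\}$. If $y\in W$, then $\omega_{L/2}(y)<1$.
Therefore, for each $L'\le L/2$, the dyadic cube $S_{L'}(y)$ of side $L'$ that
contains $y$ is clear, and so are the cubes of side $L'$ that touch it. The element
containing $y$ is thus joined to $S_{L/2}(y)$ by the path
$S_1(y),S_2(y),\dots,S_{L/2}(y)$. The set of points $y$ whose path uses a given
edge $e$ has measure at most $c_e$. It follows that
\[
\int_W|\bar p(y)-x_{S_{L/2}(y)}|^2\,dy\lesssim\Lambda\,\cE(x).
\]
Put $p_L:=\sum_Sx_S\psi_S$. The sum runs over the clear cubes of side $L/2$, and
$\psi_S$ is the multilinear hat function with support $2\overline S$ and value $1$
at the centre of $S$. Near a point of $W$ these functions add up to one. Thus, for
almost every $y\in W$,
\[
|p_L(y)-x_{S_{L/2}(y)}|+L|\nabla p_L(y)|\lesssim\sum_{S}|x_S-x_{S_{L/2}(y)}|,
\]
where $S$ runs over the cubes of side $L/2$ that touch $S_{L/2}(y)$. Consequently,
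$\norm{\bar p-p_L}_W+L\norm{\nabla p_L}_W\lesssim\Lambda^{1/2}\cE(x)^{1/2}$. Both
$\bv_L$ and $\nabla\bv_L$ vanish almost everywhere outside $W$, so \eqref{eq:vL}
gives
\[
|(\bar p,\vdiv\bv_L)|=|(\bar p-p_L,\vdiv\bv_L)-(\nabla p_L,\bv_L)|
\lesssim\Lambda^{5/2}\cE(x)^{1/2}\norm{\nabla\bv}.
\]
Summing over $L$ proves the lemma.
\end{proof}

\subsection{Lower bound}
A clear cube may contain cavities that are almost closed, and the pressure in them
is not controlled by the pressure around them. For this reason the following
estimate allows a small exceptional set.

\begin{proposition}\label{prop:osc}
Let $p\in L^2(\Omega)$ and $\btau\in L^2(\Omega)^{d\times d}$ satisfy
$\nabla p=\bdiv\btau$ in $\Omega$. For every clear cube $S$ of side $L$ there are
numbers $c_S$ and $0\le t_S\lesssim\Lambda^{29/2}L^{-d/2}\norm\btau_{9S}$ such that
\begin{equation}\label{eq:osc}
\big|\{y\in3S:\ y\notin\Omega\ \text{ or }\ |p(y)-c_S|>t_S\}\big|\le L^d/10 .
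\end{equation}
If $\cP(S)=\emptyset$, one can take $c_S=\bar p_{3S}$.
\end{proposition}

If $\cP(S)=\emptyset$, then $9S\subset\Omega$, and the claim follows from
\eqref{eq:necas2} on $3S$ and Chebyshev's inequality. This covers the case $d=2$.
The remaining case is proved in Section~\ref{sec:3d}.

\begin{lemma}\label{lem:lower}
For all $p\in L^2(\Omega)$ we have
$\tnorm p\lesssim\Lambda^{15}\norm{\nabla p}_{-1}$.
\end{lemma}
\begin{proof}
Let $\bz\in\bV$ solve $(\nabla\bz,\nabla\bv)=(p,\vdiv\bv)$ for all $\bv\in\bV$, and
put $\btau:=\nabla\bz$. Then $\nabla p=\bdiv\btau$ in $\Omega$ and
$\norm\btau=\norm{\nabla p}_{-1}$. By \eqref{eq:necas2},
$\norm{p-\bar p}_T\lesssim\norm\btau_T$ for every element $T$. Set
$x_T:=\bar p_T$ and $x_S:=c_S$. We estimate the three types of edges.

Let $T$ and $T'$ share the face $F$, and let $\Psi_F$ be its bubble function.
Testing with $\Psi_F\bn$ gives
\[
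|x_T-x_{T'}|\lesssim|(\bar p,\vdiv(\Psi_F\bn))|
\lesssim\norm\btau_{T\cup T'}+\norm{p-\bar p}_{T\cup T'}
\lesssim\norm\btau_{T\cup T'} .
\]
If $T$ meets a clear unit cube $S$, then $T\subset3\overline S$, and
$|x_T-x_S|\lesssim\norm{p-\bar p_{3S}}_{3S}\lesssim\norm\btau_{3S}$.

Finally, let $S$ and $S'$ be joined by an edge (E3), with
$L=\ell(S)\le\ell(S')\le 2L$. Then $S\subset3S\cap3S'$, and the two exceptional
sets in \eqref{eq:osc} have total measure at most $(1+2^d)L^d/10<|S|$. Some point
of $S$ lies in neither of them, so $|x_S-x_{S'}|\le t_S+t_{S'}$.

The degrees are bounded, and the cubes $9S$ have bounded overlap on each level.
Therefore
$\cE(x)\lesssim\norm\btau^2+\sum_S\ell(S)^dt_S^2\lesssim\Lambda^{30}\norm\btau^2$.
\end{proof}

Lemmas~\ref{lem:upper} and~\ref{lem:lower} together give the main result.

\begin{theorem}\label{th:main}
Under \textup{(M1)--(M2)}, every $p\in L^2(\Omega)$ satisfies
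\[
\Lambda^{-15}\,\tnorm p\lesssim\norm{\nabla p}_{-1}\lesssim\Lambda^{7/2}\,\tnorm p .
\]
\end{theorem}

In particular, up to logarithms, the inf-sup constant is determined by the spectral
gap of a sparse graph.

\begin{corollary}\label{cor:beta}
Let $\sigma$ be the minimum of $\cE_*(\bar p)/\norm{\bar p}^2$ over the nonzero
piecewise constants $\bar p\in\rQ$, and let $\beta_*:=\min\{1,\sqrt\sigma\}$. Then
$\Lambda^{-15}\beta_*\lesssim\beta(\Omega)\lesssim\Lambda^{7/2}\beta_*$.
\end{corollary}
\begin{proof}
We have $\tnorm p\ge\beta_*\norm p$ on $\rQ$, which gives the lower bound. For the
upper bound, insert a minimiser in Theorem~\ref{th:main} and recall that
$\beta(\Omega)\le1$.
\end{proof}

\section{Clear cubes in 3D}\label{sec:3d}
In this section $d=3$, and we complete the proof of Proposition~\ref{prop:osc}. We
fill in the obstacles, starting with the smallest, while keeping an identity
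$\nabla q=\bdiv\btau+\bg$. The term $\bg$ represents the forces exerted by the
obstacles already removed, and it is measured in $L^1$. There are up to $\Lambda$
stages, so we cannot afford to multiply $\norm\bg_{L^1}$ by a fixed constant at
each of them. The next lemma provides a factor close to one.

\subsection{An extension with almost no loss}
For $D>0$, let $\cB:=\{z+(-D,D)^3:z\in D\Z^3\}$. Let $(\psi_B)_{B\in\cB}$ be the
partition of unity by trilinear hat functions with supports $\overline B$. Consider
a finite union $O$ of closed cubes $O_i$, and put $O^*:=\bigcup_i2O_i$. Call
$B\in\cB$ \emph{near} if it intersects a member of $\cB$ that meets $O^*$. Let $U$
be the union of the near cubes.

\begin{lemma}\label{lem:ext}
There is an absolute constant $\delta_0>0$ with the following property. Let
$0<\delta\le\delta_0$, and assume that
\begin{equation}\label{eq:sparse}
\sum\{\ell(O_i)^2:2O_i\cap B\ne\emptyset\}\le\delta D^2\qquad\forall B\in\cB .
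\end{equation}
Let $G$ be open and bounded, and let $q\in C^1(G\setminus O)$ be bounded with
bounded gradient. Then there are $q'\in W^{1,1}(G^{-2D})$, a set $Y$ with
$O\subset Y\subset U$, and a function $E\ge0$, such that
\begin{gather}
q'=q\ \text{ in }G^{-2D}\setminus Y,\qquad
|Y\cap B|\lesssim\delta D^3\quad\forall B\in\cB,\label{eq:ext1}\\
|\nabla q'|\le\mathbf 1_{G\setminus O}|\nabla q|+E\ \text{ a.e.\ in }G^{-2D},\qquad
\norm E_{L^1}\lesssim\delta^{1/3}\norm{\nabla q}_{L^1(U\cap G\setminus O)} .
\label{eq:ext2}
\end{gather}
All constants are absolute.
\end{lemma}
\begin{proof}
Only cubes $B\in\cB$ with $B\subset G$ are used below. They include every member of
$\cB$ that contains a point of $G^{-2D}$. We write
$V_B:=\norm{\nabla q}_{L^1(B\setminus O)}$.

\emph{Step 1 (Truncation).} Let $\chi:=\min_i\chi_i$, where $0\le\chi_i\le1$,
$\chi_i=0$ on $\frac32O_i$, $\chi_i=1$ outside $2O_i$, and
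$|\nabla\chi_i|\lesssim1/\ell(O_i)$. If $\delta_0\le1/64$, then \eqref{eq:sparse}
gives
\[
\norm{\nabla\chi}_{L^1(B)}\lesssim\delta D^2,\qquad
|O^*\cap B|\le8\delta^{3/2}D^3\le\delta D^3 .
\]
If $B$ is not near, set $q_B:=q$. If $B$ is near, choose quantiles $a_B\le b_B$ of
$q$ on $B\setminus O^*$ so that, measured within that set,
\[
|\{q<a_B\}|\le\delta D^3\le|\{q\le a_B\}|,\qquad
|\{q>b_B\}|\le\delta D^3\le|\{q\ge b_B\}| ,
\]
and set
\[
q_B:=\chi\min\{b_B,\max\{a_B,q\}\}+(1-\chi)a_B .
\]
Then $q_B\in W^{1,\infty}(B)$ takes values in $[a_B,b_B]$, and
\begin{equation}\label{eq:gradqB}
|\nabla q_B|\le\chi|\nabla q|+(b_B-a_B)|\nabla\chi| .
\end{equation}
The function $q_B$ takes each of the values $a_B$ and $b_B$ on a set of measure at
least $\delta D^3$. The Sobolev--Poincar\'e inequality
$\min_c\norm{q_B-c}_{L^{3/2}(B)}\lesssim\norm{\nabla q_B}_{L^1(B)}$ therefore gives
\[
(b_B-a_B)\delta^{2/3}D^2\lesssim V_B+(b_B-a_B)\delta D^2 .
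\]
For small $\delta_0$ the last term can be absorbed, and we obtain
\begin{equation}\label{eq:range}
(b_B-a_B)\,\delta D^2\lesssim\delta^{1/3}V_B .
\end{equation}

\emph{Step 2 (Neighbouring truncations).} Let $B$ and $B'$ intersect, so that
$|B\cap B'|\ge D^3$. If neither is near, then $q_B=q_{B'}$ on $B\cap B'$.

Suppose that both are near. Then $q_B=q=q_{B'}$ on $B\cap B'$, outside a set of
measure at most $5\delta D^3<D^3$. In particular $[a_B,b_B]$ and $[a_{B'},b_{B'}]$
intersect, so $|q_B-q_{B'}|\le(b_B-a_B)+(b_{B'}-a_{B'})$. By \eqref{eq:range},
\[
D^{-1}\norm{q_B-q_{B'}}_{L^1(B\cap B')}\lesssim\delta^{1/3}(V_B+V_{B'}).
\]

Suppose that $B$ is near and $B'$ is not. Then $B$ does not meet $O^*$, and
$q_B-q_{B'}=(a_B-q)_+-(q-b_B)_+$. Each of these two functions belongs to
$W^{1,1}(B)$ and vanishes outside a set of measure at most $\delta D^3$. By the
Sobolev--Poincar\'e inequality, its $L^{3/2}(B)$ norm is $\lesssim V_B$. H\"older's
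inequality then gives
\[
D^{-1}\norm{q_B-q_{B'}}_{L^1(B\cap B')}\lesssim\delta^{1/3}V_B .
\]

\emph{Step 3 (Gluing).} Define $q':=\sum_B\psi_Bq_B$ on $G^{-2D}$. Let $Y$ be the
union of $O^*$ and of the sets $\{y\in B\setminus O^*:q(y)\notin[a_B,b_B]\}$ over
the near cubes $B$. Then \eqref{eq:ext1} holds. At points of a cube $B'$,
\[
\nabla q'=\sum_B\psi_B\nabla q_B+\sum_B(q_B-q_{B'})\nabla\psi_B .
\]
We have $\chi=1$ on the cubes that are not near. Hence \eqref{eq:gradqB} gives the
pointwise bound in \eqref{eq:ext2} with
\[
E:=\sum_{B\text{ near}}\mathbf 1_B(b_B-a_B)|\nabla\chi|
+\frac CD\sum_{B,B'}\mathbf 1_{B\cap B'}|q_B-q_{B'}| .
\]
By \eqref{eq:range} and Step 2,
$\norm E_{L^1}\lesssim\delta^{1/3}\sum_{B\text{ near}}V_B$. Finite overlap
completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:osc}}\label{sec:proof3d}
Let $S$ be clear with side $L$, and assume $\cP(S)\ne\emptyset$. Then
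$1\le\ell(P)<\gamma L$ for all obstacles $P$. Put $\Upsilon:=\norm\btau_{9S}$. The
constants $C_1,C_2,C_3$ below are absolute and do not depend on $\gamma$.

\emph{Step 1 (Scales).} Let $M:=\Lambda^3/\gamma\ge12$ and
$r_k:=\gamma LM^{-2k}$ for $k\ge0$. Let $J$ be the first index with $r_J<1$. Then
$1\le J\le\Lambda$ by Lemma~\ref{lem:size}. For $1\le k\le J$, define
\[
\cP_k:=\{P\in\cP(S):r_k<\ell(P)\le r_{k-1}\},\qquad
D_1:=L,\qquad D_k:=Mr_{k-1}\quad(k\ge2).
\]
The sets $\cP_k$ partition $\cP(S)$. We have
$12\le12r_{k-1}\le D_k\le L$ and $D_k\le M^3r_k$. Next, define margins by
$w_J:=0$ and $w_{k-1}:=w_k+2r_k+2D_k$. Summing the geometric series gives
\begin{equation}\label{eq:margins}
w_k+2r_k\le6Mr_k\quad(1\le k\le J),\qquad w_0\le6Mr_1+2L<3L .
\end{equation}

For $P\in\cP_k$ let $O_P:=\overline P^{\,+(w_k+2r_k)}$, and put
$O^k:=\bigcup_{P\in\cP_k}O_P$. By \eqref{eq:margins},
$\ell(O_P)\le\ell(P)+12Mr_k\le2r_{k-1}$. Since
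$M^2r_k^2=r_{k-1}r_k\le r_{k-1}\ell(P)$, we also have
$\ell(O_P)^2\lesssim r_{k-1}\ell(P)$. If $2O_P$ meets a cube of side $2D_k$, then
$\overline P$ meets the concentric cube of side $5D_k$. Hence \eqref{eq:pack} shows
that $O^k$ satisfies \eqref{eq:sparse} with $D=D_k$ and
$\delta=\delta_k:=C_1r_{k-1}/D_k$, that is,
\begin{equation}\label{eq:deltas}
\delta_1=C_1\gamma,\qquad\delta_k=C_1\gamma\Lambda^{-3}\quad(k\ge2).
\end{equation}
We require $C_1\gamma\le\delta_0$.

\emph{Step 2 (Removing the obstacles).} For $0\le k\le J$, let
\[
X_k:=(9S)^c\cup\bigcup_{i\le k}\bigcup_{P\in\cP_i}\overline P,\qquad
G_k:=\R^3\setminus X_k^{+w_k}.
\]
By downward induction we construct $q_k\in L^1_{\rm loc}(G_k)$,
$\btau_k\in L^2(\R^3)$ and $\bg_k\in L^1(\R^3)$ such that
\begin{equation}\label{eq:ind}
\nabla q_k=\bdiv\btau_k+\bg_k\quad\text{in }G_k,\qquad
\norm{\btau_k}_{\R^3}\le\Upsilon .
\end{equation}
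Lemma~\ref{lem:cover} gives $G_J\subset9S\cap\Omega$. We can therefore start with
$q_J:=p$, $\btau_J:=\mathbf 1_{9S}\btau$ and $\bg_J:=\boldsymbol0$.

Let $k\ge1$. Denote by a tilde the convolution with a fixed smooth probability
density supported in $(-1,1)^3$, rescaled by $r_k$. On
$\widetilde G_k:=G_k^{-2r_k}$, the function $\tilde q_k$ is smooth, it is bounded
together with its gradient, and
$\nabla\tilde q_k=\bdiv\tilde\btau_k+\tilde\bg_k$. Observe that
\[
\widetilde G_k=G\setminus O^k\quad\text{and}\quad G^{-2D_k}=G_{k-1},
\qquad\text{where }G:=\R^3\setminus X_{k-1}^{+(w_k+2r_k)} .
\]
Apply Lemma~\ref{lem:ext} to $\tilde q_k$ with $O=O^k$, $D=D_k$ and
$\delta=\delta_k$. Call the resulting objects $q_{k-1}$, $U_k$, $Y_k$ and $E_k$.
Set $\btau_{k-1}:=\tilde\btau_k$. Set
$\bg_{k-1}:=\nabla q_{k-1}-\bdiv\tilde\btau_k$ in $G_{k-1}$, and zero elsewhere.
Then \eqref{eq:ind} holds with $k-1$ in place of $k$.

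\emph{Step 3 (The accumulated force).} Almost everywhere in
$G_{k-1}\setminus U_k$ we have $\bg_{k-1}=\tilde\bg_k$. In $G_{k-1}\cap U_k$,
\eqref{eq:ext2} gives
$|\bg_{k-1}|\le|\tilde\bg_k|+2|\bdiv\tilde\btau_k|+E_k$. Moreover,
\[
\norm{E_k}_{L^1}\le C_2\delta_k^{1/3}
\big(\norm{\bg_k}_{L^1}+\norm{\bdiv\tilde\btau_k}_{L^1(U_k)}\big).
\]
By Lemma~\ref{lem:cover}, $\cP_k$ has at most $L/r_k$ members. Each of them
produces a bounded number of near cubes, so $|U_k|\lesssim LD_k^3/r_k$. Hence
\[
\norm{\bdiv\tilde\btau_k}_{L^1(U_k)}\lesssim|U_k|^{1/2}r_k^{-1}\Upsilon
\lesssim(D_k/r_k)^{3/2}L^{1/2}\Upsilon\le M^{9/2}L^{1/2}\Upsilon .
\]
We arrive at the recursion
\[
\norm{\bg_{k-1}}_{L^1}\le(1+C_2\delta_k^{1/3})\norm{\bg_k}_{L^1}
+CM^{9/2}L^{1/2}\Upsilon .
\]
By \eqref{eq:deltas} and $J\le\Lambda$, the product of all the factors
$1+C_2\delta_k^{1/3}$ is bounded by an absolute constant. Therefore
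\begin{equation}\label{eq:force}
\max_{0\le k\le J}\norm{\bg_k}_{L^1}\lesssim\Lambda M^{9/2}L^{1/2}\Upsilon .
\end{equation}

\emph{Step 4 (The good set).} Let $H:=3S\setminus\bigcup_kY_k$. Since $D_k\le L$,
\eqref{eq:ext1} and \eqref{eq:deltas} give
\[
|3S\setminus H|\le C_3L^3\sum_k\delta_k\le2C_1C_3\gamma L^3 .
\]
We now fix $\gamma:=\min\{1/12,\ \delta_0/C_1,\ 1/(40C_1C_3)\}$, so that
$|3S\setminus H|\le L^3/20$.

For $i\le k$ we have $w_k+2r_k\le w_i+2r_i\le w_0<3L$. Also, $H$ avoids every
$O^i$ and has distance at least $3L$ from $(9S)^c$. Thus $H\subset\widetilde G_k$
for all $k\ge1$, and $H\subset G_k$ for all $k\ge0$. In particular,
$H\subset\Omega$. By \eqref{eq:ext1}, $q_{k-1}=\tilde q_k$ on $H$, and hence
\begin{equation}\label{eq:tele}
p=q_0+\sum_{k=1}^J(q_k-\tilde q_k)\qquad\text{on }H .
\end{equation}

\emph{Step 5 (Oscillation).} Let $R$ be a cube of the lattice of side $r_k$ that
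meets $\widetilde G_k$. Then $3\overline R\subset G_k$. With $c$ the mean of $q_k$
over $3R$, \eqref{eq:necas1} gives
\[
\norm{q_k-\tilde q_k}_{L^1(R)}\le2\norm{q_k-c}_{L^1(3R)}
\lesssim r_k^{3/2}\norm{\btau_k}_{3R}+r_k\norm{\bg_k}_{L^1(3R)} .
\]
There are $O((L/r_k)^3)$ such cubes, so
$\norm{q_k-\tilde q_k}_{L^1(H)}\lesssim L^{3/2}\Upsilon+r_k\norm{\bg_k}_{L^1}$.
By \eqref{eq:margins}, $3\overline S\subset G_0$. Let $c_S$ be the mean of $q_0$
over $3S$. Then \eqref{eq:necas1} gives
$\norm{q_0-c_S}_{L^1(3S)}\lesssim L^{3/2}\Upsilon+L\norm{\bg_0}_{L^1}$. Combining
these bounds with \eqref{eq:force}, \eqref{eq:tele} and $\sum_kr_k\le L$, we obtain
\[
\norm{p-c_S}_{L^1(H)}\lesssim\Lambda M^{9/2}L^{3/2}\Upsilon
\lesssim\Lambda^{29/2}L^{3/2}\Upsilon .
\]
Put $t_S:=20L^{-3}\norm{p-c_S}_{L^1(H)}$. Then $|p-c_S|\le t_S$ on $H$, outside a
set of measure at most $L^3/20$. This proves \eqref{eq:osc}. \qed

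\section{Finite element discretisation}\label{sec:fem}
We now apply Theorem~\ref{th:main} to the discrete problem, using the weighted
norms
\[
\norm q_\rQ^2:=\frac1{2\mu}\tnorm q^2+\frac1\lambda\norm q^2,\qquad
\norm{(\bv,q)}_{\bV\times\rQ}^2:=\norm\bv_\bV^2+\norm q_\rQ^2 .
\]

\subsection{Discrete spaces and global inf-sup condition}
Let $\rQ_h\subset\rQ$ consist of the discontinuous piecewise polynomials of total
degree at most $k$. Let $\bV_h\subset\bV$ be the Lagrange space of total degree
$k+d$ on simplices ($k\ge0$), or of degree $k+1$ in each variable on cubes
($k\ge1$). The discrete problem is
\begin{equation}\label{eq:discrete}
(\bu_h,p_h)\in\bV_h\times\rQ_h:\qquad
\cA(\bu_h,p_h;\bv,q)=(\fb,\bv)\quad\forall(\bv,q)\in\bV_h\times\rQ_h .
\end{equation}

For $\bv\in\bV$, let $\mathbf I\bv\in\bV_h$ be the piecewise linear or multilinear
function defined as follows. It vanishes at the vertices on $\partial\Omega$. At
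every other vertex it equals the mean of $\bv$ over the unit cube centred there.
Each element lies in a cube of side $5$ that also contains the triples of the unit
cubes centred at its vertices. The Poincar\'e inequality on that cube and
Lemma~\ref{lem:fried} give
\begin{equation}\label{eq:clement}
\norm{\bv-\mathbf I\bv}+\norm{\nabla\mathbf I\bv}\lesssim\norm{\nabla\bv}.
\end{equation}

\begin{lemma}\label{lem:fortin}
For all $q\in\rQ_h$ we have $|q|_{\bV_h}\le|q|_\bV\lesssim|q|_{\bV_h}$.
\end{lemma}
\begin{proof}
The first inequality is clear. Let
$s:=\sup_{\bv\in\bV_h}(q,\vdiv\bv)/\norm{\nabla\bv}$, and let $\Psi_T$ and $\Psi_F$
be the element and face bubble functions. Testing with
$\sum_T\Psi_T\nabla q\in\bV_h$ gives
$\norm{q-\bar q}^2\lesssim\sum_T\norm{\nabla q}_T^2\lesssim s^2$. Testing with
$\sum_F\jump{\bar q}\Psi_F\bn\in\bV_h$ then gives
$\sum_F\jump{\bar q}^2\lesssim s^2+\norm{q-\bar q}^2\lesssim s^2$. For $\bv\in\bV$
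and $\bw:=\bv-\mathbf I\bv$,
\[
(q,\vdiv\bv)=(q,\vdiv\mathbf I\bv)+(q-\bar q,\vdiv\bw)
+\sum_F\int_F\jump{\bar q}\,\bw\cdot\bn .
\]
By \eqref{eq:clement} and the trace inequality, the right-hand side is
$\lesssim s\norm{\nabla\bv}$.
\end{proof}

\begin{theorem}\label{th:infsup}
Let $\mathbf X$ be either $\bV\times\rQ$ or $\bV_h\times\rQ_h$. For all $\mu>0$,
$\lambda\in(0,\infty]$ and $(\bw,r)\in\mathbf X$,
\[
\Lambda^{-30}\norm{(\bw,r)}_{\bV\times\rQ}\lesssim
\sup_{(\bv,q)\in\mathbf X}\frac{\cA(\bw,r;\bv,q)}{\norm{(\bv,q)}_{\bV\times\rQ}}
\lesssim\Lambda^{7}\norm{(\bw,r)}_{\bV\times\rQ}.
\]
In particular, \eqref{eq:weak} and \eqref{eq:discrete} are uniquely solvable.
\end{theorem}
\begin{proof}
Let $\mathbf W$ be the velocity space of $\mathbf X$. Theorem~\ref{th:main} and
Lemma~\ref{lem:fortin} give
$\Lambda^{-15}\norm\cdot_{\bV\times\rQ}\lesssim N_{\mathbf W}
\lesssim\Lambda^{7/2}\norm\cdot_{\bV\times\rQ}$ on $\mathbf X$. Now apply
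Lemma~\ref{lem:infsup}. Solvability follows because $\cA$ is symmetric and
$\mathbf X$ is complete; for fixed $\Omega$, the norm $\tnorm\cdot$ is equivalent
to the $L^2$ norm on $\rQ$.
\end{proof}

\subsection{A nearly linear time solver}
We count arithmetic operations on real numbers and use two known results.

First, let $\mathsf L$ be the Laplacian of a connected weighted graph with $O(n)$
vertices and edges. The randomised algorithm of Kyng and Sachdeva
\cite[Theorem~1.1]{KS} runs in expected time $O(n\Lambda^3)$. It returns a Cholesky
factorisation, with $O(n\Lambda^3)$ entries, of a matrix $\mathsf Z$. With high
probability, $\frac12\mathsf L\preceq\mathsf Z\preceq\frac32\mathsf L$, whatever
the weights are.

Second, consider a symmetric system with a symmetric positive definite
preconditioner. If the moduli of the preconditioned eigenvalues lie in
$[\alpha_1,\alpha_2]$, then MINRES reduces the preconditioned residual by a factor
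$\epsilon$ in $O(\frac{\alpha_2}{\alpha_1}\log\frac2\epsilon)$ steps \cite{ESW}.

\begin{theorem}\label{th:solver}
Assume \textup{(M1)--(M2)}, and let the load vector and $0<\epsilon<1$ be given.
There is a randomised algorithm with expected cost
$O(n\Lambda^{41}\log(2/\epsilon))$ that, with high probability, returns
$(\bu_h',p_h')\in\bV_h\times\rQ_h$ with
\[
\norm{(\bu_h-\bu_h',p_h-p_h')}_{\bV\times\rQ}
\le\epsilon\norm{(\bu_h,p_h)}_{\bV\times\rQ}.
\]
The constant in the cost depends only on $\rho$ and $k$.
\end{theorem}
\begin{proof}
We first construct a block diagonal preconditioner.

For the velocity, scaling gives
$\norm\bv_\bV^2\approx\mu\sum_T\sum_{i,j}|\bv_i-\bv_j|^2$ on $\bV_h$, where $i$ and
$j$ run over the Lagrange nodes of $T$. Merge the nodes on $\partial\Omega$ into
one grounded node. For each component of $\bv$, the right-hand side is then the
energy of a connected graph of size $O(n)$.

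For the pressure, the splitting $q=\bar q+(q-\bar q)$ is orthogonal for
$\norm\cdot_\rQ$. On the second part, the norm is given by a multiple of the
elementwise mass matrix. On the first part, it is the minimal energy of the pore
network with its conductances divided by $2\mu$. If $\lambda<\infty$, each element
$T$ is in addition joined to a grounded node with conductance $|T|/\lambda$.
Constants are orthogonal to $\rQ$ for this quadratic form, so we extend functionals
on $\rQ$ by letting them vanish on constants.

For both graphs, the squared dual norm of a functional is
$\mathsf r^{\mathsf T}\mathsf L^+\mathsf r$. Here $\mathsf r$ lists the values of
the functional on the nodal basis functions, or on the indicator functions of the
elements. It is zero at the cubes of the network, and its entry at the grounded
node makes its sum zero. Replace $\mathsf L^+$ by $\mathsf Z^+$. Together with
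Lemma~\ref{lem:size}, this gives a symmetric positive definite preconditioner whose
norm is $\approx\norm\cdot_{\bV\times\rQ}$. It costs $O(n\Lambda^3)$ operations to
build and to apply.

By Theorem~\ref{th:infsup}, the moduli of the preconditioned eigenvalues lie in
$[c\Lambda^{-30},C\Lambda^7]$. Starting MINRES from zero, it is therefore enough to
reduce the residual by a factor $c'\epsilon\Lambda^{-37}$. This takes
$O(\Lambda^{38}\log(2/\epsilon))$ steps.
\end{proof}

\subsection{A posteriori error control}
Let $(\bu_h',p_h')\in\bV_h\times\rQ_h$ be arbitrary, for instance an iterate of the
solver. Put $\bsigma_h:=2\mu\beps(\bu_h')-p_h'\mathbb I$, and let $\fb_h$ be the
elementwise $L^2$ projection of $\fb$ onto polynomials of degree $k$. The residuals
are
\[
R_1(\bv):=(\fb,\bv)-(\bsigma_h,\nabla\bv),\qquad
R_2(q):=(\vdiv\bu_h'+\lambda^{-1}p_h',q).
\]
Recalling that the mesh size is $1$, we define
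\begin{gather*}
\Xi^2:=\sum_T\norm{\fb_h+\bdiv\bsigma_h}_T^2+\sum_F\norm{\jump{\bsigma_h\bn}}_F^2,
\qquad\eta^2:=\frac1{2\mu}\norm{\fb-\fb_h}^2,\\
\Theta^2:=\frac1{2\mu}\Xi^2+\norm{R_1}_{\bV_h'}^2+\norm{R_2}_{\rQ'}^2 .
\end{gather*}
By the proof of Theorem~\ref{th:solver}, local integrals and one application of the
preconditioner give the two dual norms up to a constant factor.

\begin{theorem}\label{th:apost}
The error $\mathrm e:=\norm{(\bu-\bu_h',p-p_h')}_{\bV\times\rQ}$ satisfies
\[
\mathrm e\lesssim\Lambda^{30}(\Theta+\eta),\qquad
\Theta\lesssim\Lambda^7\mathrm e+\eta .
\]
\end{theorem}
\begin{proof}
We have $\cA(\bu-\bu_h',p-p_h';\bv,q)=R_1(\bv)+R_2(q)$. By
Theorem~\ref{th:infsup},
\[
\Lambda^{-30}\mathrm e\lesssim\norm{R_1}_{\bV'}+\norm{R_2}_{\rQ'}
\lesssim\Lambda^7\mathrm e .
\]
Write $R_1(\bv)=R_1(\mathbf I\bv)+R_1(\bv-\mathbf I\bv)$ and integrate the second
term by parts. Then \eqref{eq:clement} gives
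$\norm{R_1}_{\bV'}\lesssim\norm{R_1}_{\bV_h'}+(2\mu)^{-1/2}\Xi+\eta$. Conversely,
$\norm{R_1}_{\bV_h'}\le\norm{R_1}_{\bV'}$. Testing $R_1$ with the element and face
residuals, multiplied by $\Psi_T$ and $\Psi_F$, gives the standard bound
$(2\mu)^{-1/2}\Xi\lesssim\norm{R_1}_{\bV'}+\eta$ \cite{Verfurth}. Its constant
depends only on $\rho$ and $k$.
\end{proof}

\section{Examples}\label{sec:examples}
The two examples below can be worked out by hand. Both domains are meshed by cubes
of side $1/2$.

\subsection{Example 1: A long channel}
Let $\Omega=(0,N)\times(0,1)^{d-1}$ with $N\in\mathbb N$, so that $n\approx N$. No
cube is clear, and the network is a strip of unit resistors. Its spectral gap is
$\sigma\approx n^{-2}$, and Corollary~\ref{cor:beta} recovers the known order
$\beta(\Omega)\approx n^{-1}$ \cite{CO} up to logarithms. The $L^2$ norm of a linear
pressure exceeds its natural norm by a factor of order $n$.

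\subsection{Example 2: A dilute cloud of grains in 3D}\label{sec:ex2}
This example shows why clear cubes must be allowed to contain obstacles. Let $j$ be
a large integer, $N:=j^3$, and
\[
\Omega:=(0,N)^3\setminus K,\qquad K:=\bigcup_{z\in j^2\Z^3}(z+[0,1]^3),\qquad
p(y):=y_1 .
\]
Fix a nonzero function $0\le\phi\in C_c^\infty((0,1)^3)$, and put
$\bv(y):=\min\{1,\dist(y,K)\}\,\phi(y/N)\,\boldsymbol e_1$. There are $j^3=N$ grains
in the box, so $\norm{\nabla\bv}^2\lesssim N$. On the other hand,
$|(p,\vdiv\bv)|=\int_\Omega v_1\gtrsim N^3$. Hence
$\norm{\nabla p}_{-1}\gtrsim N^{5/2}$, while
\[
\norm{\dist(\cdot,\Omega^c)\nabla p}\lesssim j^2N^{3/2}=N^{13/6}.
\]
Every pressure norm bounded by this distance-weighted Darcy norm is therefore too
small by a factor of at least $N^{1/3}\approx n^{1/9}$. The pore network, which
here has clear cubes of side comparable to $N$, is correct up to logarithms.

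\end{document}
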